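\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{notation}{Notation}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Nonlinear instability in ideal MHD]{From the energy principle to nonlinear instability for three-dimensional ideal MHD equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study smooth static equilibria of the three-dimensional ideal MHD equations, compressible or incompressible, in a perfectly conducting vessel of any shape. Suppose that some displacement lowers the potential energy to second order and that the field lines separate at most polynomially. We construct a smooth solution which leaves the equilibrium exponentially from $t=-\infty$. This gives nonlinear instability from $C^\infty$ to $L^1$, with no symmetry, growing eigenmode or spectral gap assumed. Applications include the ideal Parker instability, sheared fields, pinches and tori with nested flux surfaces. With no condition on the field lines we prove Lyapunov instability in $C^2$.
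\end{abstract}

\maketitle

\section{Introduction}

The stability of a plasma at rest, in a star or in a fusion device, is usually decided by the energy principle of Bernstein, Frieman, Kruskal and Kulsrud \cite{BFKK}. That principle concerns the linearized equations. Hwang \cite{H} passed from it to nonlinear instability for three families of plane-stratified states, using two-dimensional normal modes.

The aim of this article is to make the same passage for general three-dimensional equilibria, where growing normal modes need not exist.

Let $\Omega$ be a bounded connected open set with smooth, possibly empty, boundary in $\mathbb R^a\times\mathbb T^{3-a}$, where $0\le a\le3$ and the periods are arbitrary. Let $\vec g$ be a smooth curl-free field on $\overline\Omega$. The ideal MHD system with a perfectly conducting wall is
\begin{equation}\label{mhd}
\begin{gathered}
\rho_t+\dv(\rho v)=0,\qquad S_t+v\cdot\nabla S=0,\\
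\rho(v_t+v\cdot\nabla v)+\nabla q=B\cdot\nabla B+\rho\vec g,\qquad q=p+\tfrac12|B|^2,\\
B_t=\nabla\times(v\times B),\qquad \dv B=0,\\
v\cdot n=B\cdot n=0\quad\text{on }\partial\Omega .
\end{gathered}
\end{equation}
It is closed by a smooth law $\rho=R(p,S)>0$, and we put $\kappa=R_p/R$. In the \emph{compressible case} $\kappa>0$. For example $\kappa=1/(\gamma p)$ if $p=C\rho^\gamma$ or $p=e^S\rho^\gamma$. In the \emph{incompressible case} $R=S$, so that $\kappa=0$ and $\dv v=0$.

Write $U=(q,v,B,S)$. We fix a steady state $U_0=(q_0,0,B_0,S_0)$, smooth on $\overline\Omega$:
\begin{equation}\label{steady}
\nabla q_0=B_0\cdot\nabla B_0+\rho_0\vec g,\quad \dv B_0=0,\quad B_0\cdot n|_{\partial\Omega}=0,\quad \min\rho_0>0 .
\end{equation}
In the incompressible case only $\nabla q_0$ and $q-q_0$ need be single-valued.

\begin{notation}
$D=B_0\cdot\nabla$, $\langle\xi,\eta\rangle=\int_\Omega\xi\cdot\bar\eta$, $(\xi,\eta)=\langle\rho_0\xi,\eta\rangle$, and $\|\cdot\|$ is the $L^2$ norm. A vector field is \emph{tangent} if its normal component vanishes on $\partial\Omega$.
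\end{notation}

\begin{notation}
$\mathcal C$ is the space of smooth tangent fields, divergence-free in the incompressible case. Its closure for $(\cdot,\cdot)$ is $\mathcal H$. Operators on $\mathcal H$ act on other fields through the orthogonal projection onto $\mathcal H$.
\end{notation}

For $\xi\in\mathcal C$, with $\theta=\dv\xi$ and $A=\nabla^2q_0-\rho_0\nabla\vec g$, the second variation of the potential energy is
\begin{equation}\label{W}
W(\xi,\xi)=\int_\Omega|D\xi-B_0\theta|^2+\kappa_0^{-1}|\theta|^2+2\re(\bar\theta\,\xi\cdot\nabla q_0)+A\xi\cdot\bar\xi .
\end{equation}
The terms with $\theta$ are absent in the incompressible case. The linearized motion is $\xi_{tt}=L\xi$, where $L$ is the self-adjoint operator on $\mathcal H$ given by the closure of $-W$ (Section 2). The top of its spectrum is
\[
\Lambda^2=\sup_{0\ne\xi\in\mathcal C}\frac{-W(\xi,\xi)}{(\xi,\xi)} .
\]
The energy principle predicts instability when $\Lambda^2>0$, and we then take $\Lambda>0$.

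Let $\phi_t$ be the flow of $B_0$. We say that the field lines separate polynomially if, for some $C$ and $N$,
\begin{equation}\tag{P}
\sup_\Omega|\nabla\phi_t|\le C(1+|t|)^N\qquad(t\in\mathbb R).
\end{equation}
This holds for plane layers, cylindrical pinches, axisymmetric toroidal fields, and nested flux surfaces around a nondegenerate axis (Lemma \ref{lemP}). The operator $L$ is not elliptic, but under (P) its spectral theory respects smoothness.

\begin{theorem}\label{T1}
Assume (P). For every $s$ there are $C,N$ such that, for all $f\in C^\infty(\overline\Omega)$ and $\zeta\in\mathbb C\setminus\mathbb R$,
\begin{equation}\label{res}
\|(\zeta-L)^{-1}f\|_{H^s}\le C\sigma^{-N}\|f\|_{H^N},\qquad \sigma=\frac{|\im\zeta|}{(1+|\zeta|)^2}.
\end{equation}
For smooth $\chi$ supported in a compact interval $J$,
\begin{equation}\label{fc}
\|\chi(L)f\|_{H^s}\le C_{s,J}\|\chi\|_{C^{N+1}}\|f\|_{H^N}.
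\end{equation}
\end{theorem}

A smooth spectral packet can therefore replace the dominant eigenmode. This leads to our main result.

\begin{theorem}\label{T2}
Assume (P) and $\Lambda^2>0$, and let $0<\lambda<\Lambda$. There are a $C^\infty$ solution $U$ of \eqref{mhd} on $(-\infty,0]\times\overline\Omega$, a field $f\in C_c^\infty(\Omega)$ and $c>0$ such that, for all $s$ and all $t\le0$,
\begin{equation}\label{anc}
\|U(t)-U_0\|_{H^s}\le C_se^{\lambda t},\qquad (v(t),f)\ge ce^{\Lambda t}.
\end{equation}
In particular there is $\ep_0>0$ such that, for every $s$ and every small $\delta>0$, \eqref{mhd} has a smooth solution $U^\delta$ on $[0,T^\delta]$, $T^\delta=\lambda^{-1}\ln(C_s/\delta)$, with
\[
\|U^\delta(0)-U_0\|_{H^s}\le\delta,\qquad\|v^\delta(T^\delta)\|_{L^1}\ge\ep_0 .
\]
\end{theorem}

Without (P) we obtain a weaker conclusion, for every steady state \eqref{steady}.

\begin{theorem}\label{T3}
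Assume only $\Lambda^2>0$, and let $0<\lambda<\Lambda$. There are $f\in\mathcal C\cap C_c^\infty(\Omega)$ and $\ep_0>0$ such that, for small $\delta>0$, no $C^2$ solution of \eqref{mhd} with data $(\rho,v,B,S)=(\rho_0,\delta f,B_0,S_0)$ satisfies
\[
\|(\rho-\rho_0,v,B-B_0,S-S_0)(t)\|_{C^2}\le\ep_0\quad\text{for all }0\le t\le\lambda^{-1}|\ln\delta| .
\]
\end{theorem}

\begin{remark}
In Theorem \ref{T2} one solution and one $\ep_0$ serve for all $s$ and $\delta$, and a single moment of the velocity detects the instability. If the steady state and $\Omega$ are invariant under translations in $z$, each step of the proof preserves that symmetry. The theorem then also holds among $z$-independent fields, as in \cite{H}, with $\Lambda$ computed in that class.
\end{remark}

\begin{remark}
Condition (P) excludes hyperbolic field lines. For these we have only Theorem \ref{T3}, which allows the solution to lose regularity before it leaves the ball, and we do not know whether Theorem \ref{T2} holds. Vacuum regions and fields crossing the wall are not treated.
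\end{remark}

Linear instability follows from $\Lambda^2>0$ without normal modes, as Laval, Mercier and Pellat showed \cite{LMP}. The nonlinear results of \cite{H} extend the Rayleigh--Taylor theorem of Hwang and Guo \cite{HG} and use Grenier's expansion \cite{G}. Much later work has dissipation: Jiang, Jiang and Wang \cite{JJW} treat the viscous magnetic Rayleigh--Taylor problem, Jiang and Jiang \cite{JJ} the viscous Parker problem, and Jiang, Jiang and Zhao \cite{JJZ} a plane inviscid fluid with damping.

For the ideal equations, Lin, Wang and Wu \cite{LWW} prove the nonlinear magneto-rotational instability of incompressible rotating columns, which are not static. Closest to our subject is the work of Bian \cite{Bi} on analytic $\theta$- and $z$-pinches, whose setting also allows a vacuum region. Her method starts from an analytic eigenfunction whose growth rate exceeds half the spectral abscissa. All these results for ideal MHD use an eigenmode and profiles depending on one variable. For the Euler equations, Bardos, Guo and Strauss \cite{BGS} and Lin and Zeng \cite{LZ} allow general steady flows, given an eigenvalue or a spectral gap that is large compared with the Lyapunov exponent of the flow. To our knowledge, Theorem \ref{T2} is new even for the ideal Parker instability of a plane layer.

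The main difficulty is that derivatives do not commute with $D$. The commutators are of top order, so a direct $H^s$ estimate loses the rate $\Lambda$. We average the norm along $\phi_t$ over a time $1/\nu$, as one does to build a Lyapunov metric in smooth dynamics. The commutator with $D$ then has relative size $\nu$, while by (P) the lower-order terms cost only powers of $1/\nu$. A similar average of the distance to the wall handles normal derivatives. Taking $\nu$ proportional to $\sigma$ gives \eqref{res}.

Section 2 relates $W$ to the linearized system, and Section 3 proves Theorem \ref{T1}. Section 4 gives examples with explicit criteria. Section 5 contains the approximate solution and the energy estimates. Theorems \ref{T2} and \ref{T3} are proved in Section 6.

\section{Variational framework}

Put $j\xi=(\xi,D\xi,\dv\xi)$. Then $W(\xi,\eta)=\langle K_0j\xi,j\eta\rangle$ for a smooth real symmetric matrix $K_0$ satisfying
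\begin{equation}\label{gard}
K_0y\cdot\bar y\ge c|y|^2-C|y_0|^2,\qquad y=(y_0,y_1,y_2).
\end{equation}
In the incompressible case we define $K_0$ with $1$ in place of $\kappa_0^{-1}$. Thus $W$ is closed and bounded below on the closure $\mathcal V\subset\mathcal H$ of $\mathcal C$ for the norm $\|j\xi\|$, and $L$ is defined by $(L\xi,\eta)=-W(\xi,\eta)$.

We use three standard facts. The space $\mathcal C\cap C_c^\infty(\Omega)$ is dense in $\mathcal H$. Smooth elements of $\mathcal V$ belong to $\mathcal C$, by continuity of the normal trace. The $H^1$ closure $\mathcal V^1$ of $\mathcal C$ consists of all $H^1$ fields obeying the constraints that define $\mathcal C$.

Let a dot denote $\partial_t+v\cdot\nabla$. If $\dv B=0$, the differential equations in \eqref{mhd} are equivalent to $\mathcal N(U)=0$, where $p=q-|B|^2/2$ and
\[
\mathcal N(U)=\bigl(\kappa\dot p+\dv v,\ \ \rho\dot v+\nabla q-B\cdot\nabla B-\rho\vec g,\ \ \dot B-\kappa B\dot p-B\cdot\nabla v,\ \ \dot S\bigr).
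\]
We label the four components of such vectors by $q,v,B,S$, and write $\mathcal L$ for the linearization of $\mathcal N$ at $U_0$.

A displacement $\xi$ and the perturbation $\varpi$ of the total pressure are linked by
\begin{equation}\label{link}
\theta=\mu(\ell\xi-\varpi),\qquad \ell\xi=B_0\cdot D\xi-\xi\cdot\nabla q_0,\qquad \mu=\frac{\kappa_0}{1+\kappa_0|B_0|^2}.
\end{equation}
This determines $\varpi$ in the compressible case and says $\theta=0$ otherwise. Set
\begin{align*}
w[\xi,\varpi]&=(\varpi,\ \xi_t,\ D\xi-B_0\theta-\xi\cdot\nabla B_0,\ -\xi\cdot\nabla S_0),\\
\mathcal F(\xi,\varpi)&=D(D\xi-B_0\theta)-\nabla\varpi-\theta\nabla q_0-A\xi .
\end{align*}
The $B$ component of $w[\xi,\varpi]$ is $\nabla\times(\xi\times B_0)$. It is divergence-free, and it is tangent if $\xi$ is.

Given a source $h$, with $h_q=0$ in the incompressible case, let $w'$ satisfy
\begin{equation}\label{wp}
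\begin{gathered}
w'_v=0,\qquad\partial_tw'_B=h_B+B_0h_q,\qquad\partial_tw'_S=h_S,\\
\partial_tw'_q=\kappa_0^{-1}h_q+B_0\cdot\partial_tw'_B .
\end{gathered}
\end{equation}
In the incompressible case the last equation is replaced by $w'_q=0$. Put $\mathcal Kw'=-(\mathcal Lw')_v$.

\begin{lemma}\label{lin}
Let $\xi$ be tangent and satisfy \eqref{link}. For $\eta\in\mathcal C$,
\begin{equation}\label{weak}
\langle\mathcal F(\xi,\varpi),\eta\rangle=-W(\xi,\eta),\qquad|\langle\mathcal Kw',\eta\rangle|\le C\|w'\|\,\|j\eta\| .
\end{equation}
Moreover $w=w'+w[\xi,\varpi]$ solves $\mathcal Lw=h$ if and only if
\begin{equation}\label{second}
\rho_0\xi_{tt}=\mathcal F(\xi,\varpi)+h_v+\mathcal Kw' .
\end{equation}
\end{lemma}

\begin{proof}
We have $\mathcal Kw'=Dw'_B-\nabla w'_q$ plus terms of order zero. Since $D^*=-D$ and $\eta$ is tangent, \eqref{weak} follows by integration by parts.

Let $b$ be the $B$ component of $w[\xi,\varpi]$, and $p'=\varpi-B_0\cdot b$. By \eqref{link},
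\[
\kappa_0(p'+\xi\cdot\nabla p_0)=\kappa_0(\varpi-\ell\xi+|B_0|^2\theta)=-\theta .
\]
Hence the $q,B,S$ components of $\mathcal Lw[\xi,\varpi]$ vanish, and the density perturbation is $\rho'=-\rho_0\theta-\xi\cdot\nabla\rho_0$. Also
\[
Db+b\cdot\nabla B_0=D(D\xi-B_0\theta)-\theta DB_0-\xi\cdot\nabla(DB_0).
\]
Inserting $DB_0=\nabla q_0-\rho_0\vec g$ gives $Db+b\cdot\nabla B_0+\rho'\vec g-\nabla\varpi=\mathcal F(\xi,\varpi)$. Finally, \eqref{wp} gives $\mathcal Lw'=(h_q,-\mathcal Kw',h_B,h_S)$.
\end{proof}

\section{Linear growth in Sobolev norms}

We assume (P) in this section. Fix $d\in C^\infty(\overline\Omega)$, positive in $\Omega$ and equal to the distance to the wall near the wall. Put $n=\nabla d$ and $\partial_n=n\cdot\nabla$. If there is no wall, $d=1$.

Let $Z_1,\dots,Z_r$ generate the smooth tangent fields over $C^\infty(\overline\Omega)$. A \emph{tangential operator} of order $s$ is a combination, with smooth coefficients, of products $Z^I=Z_{i_1}\cdots Z_{i_k}$ with $|I|=k\le s$. Put
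\[
\|y\|_s^2=\sum_{|I|\le s}\|Z^Iy\|^2,\qquad\|y\|_{-1}=0,
\]
and let $H^\infty_{\tan}$ be the space on which all these norms are finite. Cutting off with functions of $d/\ep$ shows that $C_c^\infty(\Omega)$ is dense in it. So tangential operators can be integrated by parts there without boundary terms.

Every derivative of $\phi_t$ grows at most polynomially. This follows by induction from Duhamel's formula for the differentiated variational equation, whose propagator is $(\nabla\phi_{t-\tau})\circ\phi_\tau$. Dividing a function that vanishes on the wall by $d$ costs one derivative. Hence polynomial bounds also hold for all derivatives of $(d\circ\phi_t)/d$, and of the coefficients of the tangential operators
\[
Z^I_t=e^{tD}Z^Ie^{-tD},\qquad e^{tD}y=y\circ\phi_t .
\]
The group $e^{tD}$ is unitary on $L^2$.

Let $0<\nu\le1$. A function depending on $\nu$ is \emph{tempered} if each of its tangential derivatives is bounded by some $C\nu^{-N}$, uniformly in any other parameters. A tangential operator is tempered if its coefficients are. For fixed $s$ define the scalar tempered operator
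\[
G=\int_{\mathbb R}e^{-\nu|t|}\sum_{|I|\le s}(Z_t^I)^*Z_t^I\,dt .
\]

\begin{lemma}\label{mult}
Let $K$ be a tempered matrix function with $|K|\le1$ and $\re Ky\cdot\bar y\ge2\nu|y|^2$. Let $\Theta$ be a constant matrix with $|\Theta|\le1$. Let $G'$ be a tempered operator of order $2s-1$, with $G'=0$ if $s=0$. Then for $y\in H^\infty_{\tan}$,
\[
\re\langle Ky,\ Gy+[D,G]\Theta y+G'y\rangle\ge c\nu\|y\|_s^2-C\nu^{-N}\|y\|_{s-1}^2 .
\]
\end{lemma}

\begin{proof}
Put $[y]^2=\langle Gy,y\rangle$. Then $c\|y\|_s\le[y]\le C\nu^{-N}\|y\|_s$, the lower bound coming from $|t|\le1$. Let $\mathcal R$ denote any quantity of the form $C\nu^{-N}\|y\|_s\|y\|_{s-1}$. Commuting $Z_t^I$ with $K$ gives
\[
\re\langle Ky,Gy\rangle\ge2\nu[y]^2-\mathcal R,\qquad [Ky]\,[y]\le[y]^2+\mathcal R .
\]
The commutator of $D$ with $(Z_t^I)^*Z_t^I$ is the $t$ derivative of that operator. Therefore
\[
[D,G]=\nu\int_{\mathbb R}\sgn(t)\,e^{-\nu|t|}\sum_{|I|\le s}(Z_t^I)^*Z_t^I\,dt,
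\]
and $|\langle Ky,[D,G]\Theta y\rangle|\le\nu[Ky][y]$ by Cauchy--Schwarz. Integration by parts gives $|\langle Ky,G'y\rangle|\le\mathcal R$. The total is at least $\nu[y]^2-\mathcal R$, and Young's inequality finishes the proof.
\end{proof}

The matrices $K$ will arise as follows. For nonreal $\zeta$ and small $c_1,c_2>0$ let
\[
\vartheta=\frac{c_2}{1+|\zeta|}\Bigl(c_1\frac{|\im\zeta|}{1+|\zeta|}-i\sgn\im\zeta\Bigr).
\]
Then $\re\vartheta=c_1c_2\sigma$ and $\re(\vartheta\zeta)\ge c_2\sigma/2$. Let $K_0$ be any smooth real symmetric matrix satisfying an inequality of the form \eqref{gard}. If $c_1,c_2$ are small enough, the matrix $K$ of the form $\vartheta(\zeta\rho_0|y_0|^2+K_0y\cdot\bar y)$ satisfies
\begin{equation}\label{rot}
|K|\le\tfrac12,\qquad\re Ky\cdot\bar y\ge c_3\sigma|y|^2 ,
\end{equation}
and its derivatives are bounded uniformly in $\zeta$. From now on $\Theta(y_0,y_1,\dots)=(0,y_0,0,\dots)$.

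\begin{lemma}\label{tang}
If $f$ is smooth and $\xi=(\zeta-L)^{-1}f$, then $\|j\xi\|_s\le C\sigma^{-N}\|f\|_s$ for every $s$, with $C,N$ depending on $s$.
\end{lemma}

\begin{proof}
For $0<\ep\le1$ put $j_\ep\xi=(j\xi,\ep\nabla\xi)$ and
\[
a_\ep(\xi,\eta)=\zeta(\xi,\eta)+W(\xi,\eta)+\ep^2\langle\nabla\xi,\nabla\eta\rangle .
\]
Then $\vartheta a_\ep(\xi,\eta)=\langle Kj_\ep\xi,j_\ep\eta\rangle$ with $K$ as in \eqref{rot}. By the Lax--Milgram theorem there is a unique $\xi^\ep\in\mathcal V^1$ with $a_\ep(\xi^\ep,\eta)=(f,\eta)$ for all $\eta\in\mathcal V^1$.

We first check that $j_\ep\xi^\ep\in H^\infty_{\tan}$, by Nirenberg's method of translations. If $\psi_\tau$ is the flow of a tangent field $Z$, then
\[
\xi\mapsto(\det\nabla\psi_\tau)(\nabla\psi_\tau)^{-1}\,\xi\circ\psi_\tau
\]
is a group of automorphisms of $\mathcal V^1$. Its generator $\hat Z$ satisfies
\begin{equation}\label{lie}
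\hat Z\xi=Z\xi-\xi\cdot\nabla Z+(\dv Z)\xi,\qquad\dv\hat Z\xi=(Z+\dv Z)\dv\xi .
\end{equation}
Let $\Phi$ be a product of $k$ such groups, with parameters $\tau\in\mathbb R^k$. Then $\Phi\xi^\ep$ solves the coercive problem $a_\ep(\Phi^{-1}\cdot,\Phi^{-1}\eta)=(f,\Phi^{-1}\eta)$. After a change of variables in the integrals, the coefficients and data of this problem are smooth in $(\tau,x)$. So $\Phi\xi^\ep$ is a smooth function of $\tau$ with values in $\mathcal V^1$. Thus every product of operators $\hat Z$ maps $\xi^\ep$ into $\mathcal V^1$, and the claim follows.

Take $\nu=c_3\sigma/2$ and use the test function $\hat G\xi^\ep\in\mathcal V^1$, where
\[
\hat G=(-1)^s\int_{\mathbb R} e^{-\nu|t|}\sum_{|I|=s}\hat Z_{i_s,t}\cdots\hat Z_{i_1,t}\hat Z_{i_1,t}\cdots\hat Z_{i_s,t}\,dt .
\]
The operator $G_1=\hat G-G$ is tempered of order $2s-1$, and so is $[D,G_1]$. Both vanish if $s=0$. We have
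\begin{equation}\label{DG}
D(G+G_1)\xi=GD\xi+[D,G]\xi+G_1D\xi+[D,G_1]\xi .
\end{equation}
By \eqref{lie}, applying $\hat Z$ to $\xi$ acts on the triple $(\xi,\dv\xi,\ep\nabla\xi)$ as $Z$ plus a matrix whose derivatives are bounded uniformly in $\ep$. Hence, with $y=j_\ep\xi^\ep$,
\[
j_\ep\hat G\xi^\ep=Gy+[D,G]\Theta y+G'y
\]
for an operator $G'$ as in Lemma \ref{mult}. That lemma gives
\[
c\nu\|y\|_s^2\le C\nu^{-N}\bigl(\|y\|_{s-1}^2+\|f\|_s\|y\|_s\bigr).
\]
By induction $\|j_\ep\xi^\ep\|_s\le C\sigma^{-N}\|f\|_s$, uniformly in $\ep$. Any weak limit of $\xi^\ep$ in $\mathcal V$ as $\ep\to0$ solves the problem with $\ep=0$ for all $\eta\in\mathcal C$, and so equals $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For a function $u$ depending on $\zeta$ and $f$, write $u\in X^k$ if for every $s$ there are $C,N$ with
\[
\sum_{|\beta|\le k}\|\partial^\beta u\|_s\le C\sigma^{-N}\|f\|_{H^N}.
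\]
Fixed tangential operators and multiplication by $\zeta$ preserve $X^k$. The fields $\partial_i-n_i\partial_n$ are tangent. So $u\in X^{k-1}$ and $\partial_n^ku\in X^0$ imply $u\in X^k$. For functions supported in a fixed compact subset of $\Omega$, all the classes coincide.

By Lemma \ref{tang}, $\xi=(\zeta-L)^{-1}f$ lies in $X^0$ and is smooth in $\Omega$. There is $\varpi\in X^0$ satisfying \eqref{link} and $\zeta\rho_0\xi-\mathcal F(\xi,\varpi)=\rho_0f$. In the compressible case \eqref{link} defines it. In the incompressible case it is given, with mean zero, by the Helmholtz decomposition and Poincar\'e's inequality. Since $\ell^*\theta=-D(B_0\theta)-\theta\nabla q_0$, eliminating $\theta$ gives
\begin{gather}
(\zeta\rho_0+\mathcal S)\xi+\ell^*(\mu\varpi)+\nabla\varpi=\rho_0f,\qquad\dv\xi=\mu(\ell\xi-\varpi),\label{sys}\\
\mathcal S=-D^2-\ell^*\mu\ell+A .\notag
\end{gather}
The operator $\mathcal S$ differentiates only along $B_0$. Let $\mathcal S_e$ be the operator obtained from it by writing $D+e$ for each $D$.

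Suppose $\xi,\varpi\in X^{k-1}$. We show that they lie in $X^k$. The first equation in \eqref{sys} gives $\varpi\in X^k$, and the second gives $n\cdot\xi\in X^k$. Let $P=I-n\otimes n$. Let $\chi_0$ equal $1$ near the wall and be supported in a collar where $d$ is the distance. There $P$ is a projection and $\partial_nP=0$. Put $u=\chi_0P\xi$. Since $P\nabla$ is tangential, \eqref{sys} gives
\[
P(\zeta\rho_0+\mathcal S)u\in X^k .
\]
It remains to show that $\partial_n^ku\in X^0$.

The function $\alpha=Dd/d$ is smooth, and $[\partial_n,D]-\alpha\partial_n$ is tangent, as one sees by applying it to $d$. Hence $\partial_n^kD-(D+k\alpha)\partial_n^k$ is a sum of tangential operators applied to $\partial_n^i$ with $i<k$. Consequently
\[
P(\zeta\rho_0+\mathcal S_{k\alpha})\partial_n^ku=h,\qquad h\in X^0 .
\]
The term $k\alpha$ is not small, and we reduce it with a weight. Let
\[
d_\nu=\int_{\mathbb R}e^{-\nu|t|}\,d\circ\phi_t\,dt,\qquad b=\frac{d_\nu}{d_\nu+\ep},\qquad\omega=b\,\Bigl(\frac d{d_\nu}\Bigr)^k .
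\]
Integration by parts in $t$ gives $|Dd_\nu|\le\nu d_\nu$. The quotient $d_\nu/d$ is tempered and bounded below by a positive constant. So $Zd_\nu/d_\nu$ is tempered for tangent $Z$. Since $Zb=b(1-b)Zd_\nu/d_\nu$, both $b$ and $\omega$ are tempered, uniformly in $\ep>0$. Moreover
\[
\omega(D+k\alpha)=(D+e)\omega,\qquad e=(k-1+b)\frac{Dd_\nu}{d_\nu},\qquad|e|\le k\nu ,
\]
and $e$ is tempered. For fixed $\ep$ the weight $\omega$ is a smooth multiple of $d$, and $d\,\partial_n$ is tangent. Thus $\tilde u=\omega\partial_n^ku$ lies in $H^\infty_{\tan}$. It satisfies
\[
P\tilde u=\tilde u,\qquad P(\zeta\rho_0+\mathcal S_e)\tilde u=\omega h .
\]
Pair this equation with $G\tilde u$. With $y=(\tilde u,D\tilde u)$ and $\eta=PG\tilde u$, integration by parts gives
\[
\langle Ky,(\eta,D\eta)\rangle=\vartheta\langle\omega h,G\tilde u\rangle .
\]
Here $K$ is tempered and differs by $O(k\nu)$ from the matrix in \eqref{rot} built from the form
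\[
|y_1|^2-\mu|B_0\cdot y_1-y_0\cdot\nabla q_0|^2+Ay_0\cdot\bar y_0 .
\]
This form satisfies \eqref{gard}, because $\max\mu|B_0|^2<1$. So $K$ meets the hypotheses of Lemma \ref{mult} if $\nu$ is a small multiple of $\sigma$, depending on $k$. Also $\eta=(G+G_1)\tilde u$ with $G_1=[P,G]$ of order $2s-1$, so \eqref{DG} applies. Lemma \ref{mult} and induction on $s$ give $\|\tilde u\|_s\le C\sigma^{-N}\|h\|_s$, uniformly in $\ep$. Letting $\ep\to0$ and multiplying by $(d_\nu/d)^k$, we get $\partial_n^ku\in X^0$. This proves \eqref{res}.

For \eqref{fc} we use the Helffer--Sj\"ostrand formula \cite[Section 2.2]{Da},
\[
\chi(L)=\frac1\pi\int_{\mathbb C}\bar\partial\tilde\chi(\zeta)\,(L-\zeta)^{-1}\,d\re\zeta\,d\im\zeta .
\]
The extension $\tilde\chi$ of $\chi$ can be chosen with support in a fixed compact set and with $|\bar\partial\tilde\chi|\le C\|\chi\|_{C^{N+1}}|\im\zeta|^N$. Now apply \eqref{res}.
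\end{proof}

We next solve the forced linear system at every rate above $\Lambda$. Let $\mathcal E_\Gamma$ be the class of smooth real functions, defined on some $(-\infty,T]\times\overline\Omega$, for which there is $\Gamma'>\Gamma$ such that every space-time derivative is $O(e^{\Gamma't})$. A perturbation $w$ is \emph{admissible} if $w_v$ and $w_B$ are tangent and, in the incompressible case, divergence-free.

\begin{lemma}\label{forced}
Let $\Gamma>\Lambda>0$ and $h\in\mathcal E_\Gamma$, with $h_B$ tangent. In the incompressible case assume also $h_q=0$ and $\dv h_B=0$. Then there is an admissible $w\in\mathcal E_\Gamma$ with $\mathcal Lw=h$ near $t=-\infty$.
\end{lemma}

\begin{proof}
Integrating \eqref{wp} from $-\infty$ gives an admissible $w'\in\mathcal E_\Gamma$. It remains to solve \eqref{second}. Cut off $f=(h_v+\mathcal Kw')/\rho_0$ so that it vanishes after some time. For $\Gamma_1$ slightly larger than $\Gamma$, the Laplace transform $\hat f(z)$ decays rapidly in every $H^s$ along $\re z=\Gamma_1$. Put
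\[
\xi(t)=\frac1{2\pi i}\int_{\re z=\Gamma_1}e^{zt}(z^2-L)^{-1}\hat f(z)\,dz .
\]
Away from $z=\Gamma_1$, \eqref{res} bounds the resolvent from $H^N$ to $H^s$ by a power of $|z|$. Near $\zeta_0=\Gamma_1^2>\Lambda^2$ the resolvent is holomorphic in $\mathcal H$. On a small circle $|\zeta-\zeta_0|=r$ we have $|(\zeta-\zeta_0)^2-r^2|=2r|\im\zeta|$. Cauchy's formula for $((\zeta-\zeta_0)^2-r^2)^N(\zeta-L)^{-1}$ therefore bounds the resolvent from $H^N$ to $H^s$ on $|\zeta-\zeta_0|\le r/2$.

Thus all derivatives of $\xi$ are $O(e^{\Gamma_1t})$, $\xi(t)\in\mathcal C$, and $\xi_{tt}=L\xi+f$ in $\mathcal H$. We recover $\varpi\in\mathcal E_\Gamma$ from \eqref{link} or the Helmholtz decomposition, and apply Lemma \ref{lin}.
\end{proof}

\section{Examples}

We first verify (P) for the usual geometries. Cartesian coordinates are $(x,y,z)$ and cylindrical ones are $(r,\varphi,z)$.

\begin{lemma}\label{lemP}
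Condition (P) holds in each of the following cases.
\begin{enumerate}
\item[(a)] $B_0$ is constant, or $B_0=(0,b_2(x),b_3(x))$.
\item[(b)] $B_0=a(r)\partial_\varphi+b(r)\partial_z$ or $B_0=a(r,z)\partial_\varphi$, with $a,b$ smooth on $\overline\Omega$.
\item[(c)] $B_0$ has no zero in $\overline\Omega$, and $D\psi=0$ for some $\psi\in C^\infty(\overline\Omega)$ whose critical set consists of finitely many disjoint closed curves in $\Omega$, with definite transversal Hessian.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) and (b) the flow is explicit and $|\nabla\phi_t|\le C(1+|t|)$.

In (c), each critical curve has an invariant neighborhood in which $|\nabla\psi|^2$ is comparable to $|\psi-\psi_*|$, where $\psi_*$ is the critical value. So $|\nabla\psi|$ changes by a uniformly bounded factor along every noncritical field line. Along such a line use the orthonormal frame with $e_1=B_0/|B_0|$ and $e_3=\nabla\psi/|\nabla\psi|$. The flow preserves $B_0$, $\psi$ and volume. Hence $\nabla\phi_t$ is triangular in this frame and has determinant $1$. Its first and third diagonal entries are
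\[
|B_0\circ\phi_t|/|B_0|\quad\text{and}\quad|\nabla\psi|/|(\nabla\psi)\circ\phi_t| .
\]
All diagonal entries are therefore bounded above and below. The coefficient matrix of the variational equation in this frame is triangular, and its symmetric part is that of $\nabla B_0$. So it is bounded. Solving the triangular system gives $|\nabla\phi_t|\le C(1+|t|)^2$ off the critical set, and everywhere by continuity.
\end{proof}

By (c), Theorem \ref{T2} applies to any smooth tokamak or stellarator equilibrium with such nested surfaces on which $W$ takes a negative value. We now give explicit criteria for $\Lambda^2>0$. Theorem \ref{T2} applies to each.

In (1)--(3) we take $\vec g=(g,0,0)$ with $g>0$ and profiles depending on $x$, as in \cite{H}. Then $q_0'=g\rho_0$ and $A\xi\cdot\xi=g\rho_0'\xi_1^2$. In (1) and (2), $\Omega=(0,2\pi)\times\mathbb T^2$ has two walls, and $a\in C_c^\infty(0,2\pi)$. The period in $y$ is $2\pi$.

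\medskip
(1) \emph{Parker instability.} Let $\kappa_0=1/(\gamma p_0)$ and $B_0=(0,0,b(x))$, and let the period in $z$ be $2\pi/k$. Then $\Lambda^2>0$ if and only if, at some point,
\begin{equation}\label{parker}
g\rho_0'<\max\Bigl\{\frac{g^2\rho_0^2}{\gamma p_0+b^2},\ \frac{g^2\rho_0^2}{\gamma p_0}-k^2b^2\Bigr\}.
\end{equation}
Indeed, for real $\xi$ the integrand of $W$ is
\[
b^2\bigl(\xi_{1z}^2+\xi_{2z}^2+(\xi_{3z}-\theta)^2\bigr)+\gamma p_0\theta^2+2g\rho_0\xi_1\theta+g\rho_0'\xi_1^2 .
\]
The Fourier modes in $z$ decouple. Minimizing in $\theta$ bounds $W$ below by $\int(g\rho_0'-M)\xi_1^2$, where $M$ is the first entry of the maximum for the zero mode and the second entry for the other modes. As $l\to\infty$ these two bounds are approached, respectively, by
\begin{gather*}
\xi=\Bigl(a\cos ly,\ -\frac1l\Bigl(a'+\frac{g\rho_0a}{\gamma p_0+b^2}\Bigr)\sin ly,\ 0\Bigr),\\
\xi=\Bigl(a\cos ly\cos kz,\ -\frac{a'}l\sin ly\cos kz,\ -\frac{g\rho_0a}{k\gamma p_0}\cos ly\sin kz\Bigr).
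\end{gather*}
The first entry in \eqref{parker} gives the criterion of \cite{H}. As $k\to0$ the second gives Newcomb's linear criterion \cite{N}. For Parker's isothermal atmosphere \cite{P}, where $p_0/\rho_0$ and $\alpha=b^2/2p_0$ are constant, the first requires $\gamma<1-\alpha$ and so never applies when $\gamma\ge1$. The second gives nonlinear instability whenever $\gamma<1+\alpha$ and the period is long enough.

\medskip
(2) \emph{Sheared field, incompressible fluid.} Let $B_0=(0,b_2(x),b_3(x))$. For a horizontal wave vector $\mathbf k\ne0$ of the torus put $F=\mathbf k\cdot B_0$ and $\psi=k_2y+k_3z$. On $\xi=a\cos\psi\,e_x-|\mathbf k|^{-2}a'\sin\psi\,\mathbf k$, the form $W$ is a positive multiple of
\[
\int F^2\bigl(a^2+|\mathbf k|^{-2}a'^2\bigr)+g\rho_0'a^2\,dx .
\]
The infimum of the scale-invariant quotient $\int x^2a'^2/\int a^2$ is $1/4$. Concentrating $a$ at $x_0$, we find $\Lambda^2>0$ under the Suydam-type condition
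\[
F(x_0)=0,\qquad-g\rho_0'(x_0)>\frac{F'(x_0)^2}{4|\mathbf k|^2}.
\]
The case $F\equiv0$ gives the density inversion criterion of \cite{H}.

\medskip
(3) \emph{Vertical field, incompressible fluid.} Let $\Omega=\mathbb T^3$ and $B_0=(b,0,0)$ with $b$ constant. Then $\Lambda^2>0$ for every nonconstant periodic $\rho_0$ and every $b$. Indeed, on $\xi=(a\cos ly,-l^{-1}a'\sin ly,0)$ with $a$ periodic, $W$ tends to a positive multiple of $\int b^2a'^2+g\rho_0'a^2$ as $l\to\infty$. For $a=1-\ep\rho_0'$ this equals $-2\ep g\int\rho_0'^2+O(\ep^2)$. The condition $\int\rho_0'<0$, imposed in \cite{H} for this field, cannot hold for a periodic density.

\medskip
(4) \emph{The $z$-pinch, compressible or incompressible.} Let $\vec g=0$ and $B_0=a(r)\partial_\varphi$ in a periodic circular cylinder, so that $q_0'=-ra^2$. For $b(r)$ smooth and supported near the axis, take
\[
\xi=(b\cos lz,\ 0,\ -l^{-1}\partial_xb\,\sin lz).
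\]
Then $\theta=0$ and $D\xi=O(1/l)$, so $W\to\frac12\int b^2\partial_x^2q_0$. On the axis $\partial_x^2q_0=-a(0)^2$. Hence every such pinch with nonzero current density on the axis is nonlinearly unstable. The linear kink instability behind this is classical \cite{K}.

\section{Approximate solution and energy estimates}

In this section we assume (P) and $0<\Lambda/2<\lambda<\Lambda$. A function is \emph{flat} if it belongs to every $\mathcal E_\Gamma$. We begin with Grenier's expansion \cite{G}, started at $t=-\infty$ from a spectral packet and summed by Borel's method.

\begin{lemma}\label{app}
There are $f\in C_c^\infty(\Omega)$ and $U^a$ such that $U^a-U_0\in\mathcal E_\lambda$ is admissible, $\mathcal N(U^a)$ is flat, and $(v^a(t),f)\ge ce^{\Lambda t}$ near $t=-\infty$.
\end{lemma}

\begin{proof}
Choose $0\le\chi\in C_c^\infty(\lambda^2,\infty)$ with $\chi(\Lambda^2)>0$. Since $\Lambda^2$ is in the spectrum, $\chi(L)\ne0$. So $(\chi(L)f,f)>0$ for some real $f\in\mathcal C\cap C_c^\infty(\Omega)$. Put
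\[
\xi(t)=e^{t\sqrt L}\chi(L)f .
\]
Applying \eqref{fc} to the functions $\zeta^{k/2}e^{t\sqrt\zeta}\chi(\zeta)$ shows that $\xi\in\mathcal E_\lambda$. Also $\xi_{tt}=L\xi$, and by the spectral theorem
\begin{equation}\label{low}
(\xi_t,f)\ge\lambda e^{\Lambda t}(\chi(L)f,f)\qquad(t\le0).
\end{equation}
With the corresponding pressure, $w_1=w[\xi,\varpi]\in\mathcal E_\lambda$ is admissible and $\mathcal Lw_1=0$.

Let $U^J=U_0+w_1+\dots+w_J$, with admissible $w_k\in\mathcal E_{k\lambda}$. Suppose that $\mathcal N(U^J)\in\mathcal E_{(J+1)\lambda}$, which is true for $J=1$. The bracket of two tangent fields is tangent, and the bracket of two divergence-free fields is divergence-free. So $h=-\mathcal N(U^J)$ satisfies the constraints in Lemma \ref{forced}. As $(J+1)\lambda>\Lambda$, there is an admissible $w_{J+1}\in\mathcal E_{(J+1)\lambda}$ with $\mathcal Lw_{J+1}=h$. Taylor's formula gives
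\[
\mathcal N(U^{J+1})=\mathcal N(U^J+w_{J+1})-\mathcal N(U^J)-\mathcal Lw_{J+1}\in\mathcal E_{(J+2)\lambda}.
\]

Let $\chi_1$ be smooth, equal to $1$ for $t\le-1$ and to $0$ for $t\ge0$. Choose $t_k\to\infty$ so fast that the derivatives of order at most $k$ of $\chi_1(t+t_k)w_k$ are bounded by $2^{-k}e^{k\lambda t}$. Put $U^a=U_0+\sum_k\chi_1(t+t_k)w_k$. For every $J$, all derivatives of $U^a-U^J$ are $O(e^{(J+1)\lambda t})$. Hence $\mathcal N(U^a)$ is flat. The lower bound follows from \eqref{low} and $2\lambda>\Lambda$.
\end{proof}

To correct $U^a$ we write the system so that linear iteration preserves both wall conditions. For this we add terms of order zero to both sides, in the spirit of \cite{YM,Se1}.

\emph{Compressible case.} Let $\II=\nabla^2d$, and let $M(U)$ be the symmetric positive matrix of the form
\[
\kappa(w_q-B\cdot w_B)^2+\rho|w_v|^2+|w_B|^2+w_S^2 .
\]
Define
\begin{align*}
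\mathcal B(U)w&=\bigl(0,\ [\rho\II(v,w_v)-\II(B,w_B)]n,\ [\II(v,w_B)-\II(B,w_v)]n,\ 0\bigr),\\
\mathcal P(U)w&=M(U)(\partial_t+v\cdot\nabla)w-(0,B\cdot\nabla w_B,B\cdot\nabla w_v,0)\\
&\qquad+(\dv w_v,\nabla w_q,0,0)+\mathcal B(U)w,\\
F(U)&=(0,\rho\vec g,0,0)+\mathcal B(U)U .
\end{align*}
Then $\mathcal N(U)=\mathcal P(U)U-F(U)$ and $F_B=0$.

\emph{Incompressible case.} We drop the $q$ component and the term $(\dv w_v,\nabla w_q,0,0)$, and we add $-\nabla q[U]$ to $F_v$. Here $q[U]-q_0$ has mean zero and $q=q[U]$ solves
\begin{equation}\label{neu}
\begin{aligned}
\dv(\rho^{-1}\nabla q)&=\dv\vec g-\partial_iv_k\,\partial_kv_i+\partial_i(B_k/\rho)\,\partial_kB_i-c_U&&\text{in }\Omega,\\
\partial_nq&=\rho\,\vec g\cdot n+\rho\II(v,v)-\II(B,B)&&\text{on }\partial\Omega .
\end{aligned}
\end{equation}
The constant $c_U(t)$ is the one that makes this problem solvable. Then $F_v$ is tangent.

Call $U$ or $w$ \emph{tangent} if its $v$ and $B$ components are. Call a source $h$ \emph{compatible} if $h_B$ is tangent and, in the incompressible case, $h_v$ is too. For tangent $U$ we have on the wall
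\begin{equation}\label{wall}
\begin{aligned}
n\cdot(\mathcal P(U)w)_B&=(\partial_t+v\cdot\nabla)(n\cdot w_B)-B\cdot\nabla(n\cdot w_v),\\
n\cdot(\mathcal P(U)w)_v&=\rho(\partial_t+v\cdot\nabla)(n\cdot w_v)-B\cdot\nabla(n\cdot w_B),
\end{aligned}
\end{equation}
the second identity in the incompressible case only. So $\mathcal P(U)w$ and $F(U)$ are compatible when $U$ and $w$ are tangent.

In the incompressible case let $|w(t)|_m=\|w(t)\|_{H^m}$. In the compressible case we use the anisotropic norms of \cite{Ch,Gu,YM},
\[
|w(t)|_m=\sum_{i+|I|+2k\le m}\|\partial_t^iZ^I\partial_n^kw(t)\| .
\]
We call $i+|I|+2k$ the weight of the derivative. A derivative of weight $m'$ is bounded in $L^\infty$ by $C|w|_{m'+4}$.

Fix $T_0$ and $\ep_1>0$ such that $U^a+\bar w$ stays in a compact set where $M$ is smooth and positive whenever $t\le T_0$ and $\|\bar w\|_{L^\infty}\le\ep_1$. In the next two lemmas $T\le T_0$, and $\bar w$ is flat and tangent on $(-\infty,T]$ with $\|\bar w\|_{L^\infty}\le\ep_1$. The constants $C_m$ depend only on $m$, $U^a$ and a bound for $\sup_t|\bar w|_{m-1}$.

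We quote the following linear result \cite{R,Gu,OSY,Se2}. Consider a symmetric hyperbolic system with smooth coefficients on $[t_0,t_1]\times\overline\Omega$. Suppose that the boundary matrix has constant rank on the wall and that the boundary condition is maximal nonnegative, both being independent of $t$. Then for every smooth source vanishing near $t_0$ there is a smooth solution vanishing near $t_0$. By finite speed of propagation this statement is local, so periodic directions are allowed.

\begin{lemma}\label{energy}
If $h$ is flat and compatible, then $\mathcal P(U^a+\bar w)w=h$ has a unique flat tangent solution on $(-\infty,T]$. For $m\ge12$,
\begin{equation}\label{en}
\begin{gathered}
|w(t)|_m\le C_m\int_{-\infty}^t\mathcal R\,d\tau,\\
\mathcal R=|w|_m+|h|_m+|\bar w|_m\bigl(|w|_{m-1}+|h|_{m-1}\bigr).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
We first prove \eqref{en} for flat solutions, assuming in the compressible case that $w_v$ is tangent.

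In the incompressible case the boundary matrix vanishes. Multiply the system by $M^{-1}$, apply $\partial^\beta$ with $|\beta|\le m$, and pair with $M\partial^\beta w$. There is no boundary term, and Moser's product and commutator inequalities give \eqref{en}.

In the compressible case we follow the usual splitting into characteristic and noncharacteristic parts \cite{Gu}. Localize by a partition of unity. Interior pieces are estimated in the standard way. Near the wall take coordinates with $x_0=t$ and $x_3=d$, and write $w_v$ in an orthonormal frame containing $n$. The localized unknown, still called $w$, solves
\[
\mathcal Tw+E\partial_3w=h',\qquad\mathcal T=\sum_{i=0}^3A^i\partial_i,\qquad|h'|_m\le C_m\mathcal R .
\]
The $A^i$ are symmetric smooth functions of $(t,x,\bar w)$, with $A^0\ge c$ and $A^3=0$ on $x_3=0$. The constant matrix $E$ exchanges $w_q$ and $n\cdot w_v$ and annihilates the other components. We use the derivatives
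\[
Y=\partial_0^{\beta_0}\partial_1^{\beta_1}\partial_2^{\beta_2}(x_3\partial_3)^{\beta_3}\partial_3^k,\qquad\text{of weight }\langle Y\rangle=|\beta|+2k\le m .
\]
The commutator $[Y,\partial_3]$ is a combination of operators $Y''\partial_3$ with $\langle Y''\rangle\le m-1$. We claim that
\begin{equation}\label{comm}
\|[Y,\mathcal T]w\|+|\mathcal Tw|_{m-1}\le C_m\mathcal R .
\end{equation}
Each term to be estimated has the form $Y'A^i\cdot Y''\partial_iw$, with $\langle Y'\rangle+\langle Y''\rangle\le m$ and $\langle Y''\rangle\le m-1$. There are three cases.
\begin{itemize}
\item Suppose $i=3$ and $\langle Y''\rangle=m-1$. Then $Y'$ is tangential, so $|Y'A^3|\le C_mx_3$. The operator $x_3Y''\partial_3$ has weight $m$, so the term is at most $C_m|w|_m$.
\item Otherwise $Y''\partial_i$ has weight at most $m$. If $\langle Y'\rangle\le m/2+1$, then $Y'A^i$ is bounded, since $m/2+5\le m-1$.
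\item If $\langle Y'\rangle>m/2+1$, then $\|Y''\partial_iw\|_{L^\infty}\le C|w|_{m-1}$, and the chain rule gives $\|Y'A^i\|\le C_m(1+|\bar w|_m)$.
\end{itemize}
This proves \eqref{comm}. With the equation it gives
\begin{equation}\label{nonchar}
|\partial_3E^2w|_{m-1}\le C_m\mathcal R .
\end{equation}

If $k=0$, then $Yw$ satisfies the boundary condition, so $EYw\cdot Yw=0$ on the wall. By \eqref{comm} and \eqref{nonchar}, $\|(\mathcal T+E\partial_3)Yw\|\le C_m\mathcal R$. The $L^2$ energy identity then bounds $\|Yw(t)\|$ by $C_m\int^t\mathcal R$.

If $k\ge1$, then \eqref{nonchar} and $|A^3|\le C_mx_3$ give
\[
\|\partial_tYE^2w\|+\|\mathcal TYE^2w\|\le C_m\mathcal R .
\]
Integrating in time bounds $YE^2w$. For the projection $\Pi=I-E^2$ we have $\Pi E=0$, and so
\[
\Pi\mathcal T\Pi\,Yw=\Pi\bigl(Yh'-[Y,\mathcal T]w-\mathcal TYE^2w\bigr).
\]
This is a symmetric hyperbolic system for $\Pi Yw$ with zero boundary matrix, and its source is bounded by $C_m\mathcal R$. Its energy identity completes the proof of \eqref{en}.

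For existence, replace $h$ by $(1-\chi_1(t+i))h$. In the compressible case the quoted result applies with the condition $n\cdot w_v=0$, since the boundary matrix has rank two. In the incompressible case we extend the coefficients and source beyond $\Omega$, solve the Cauchy problem and restrict. The solutions are tangent, by \eqref{wall} and an energy estimate on $\partial\Omega$. By \eqref{en} and Gronwall's inequality, they and their differences obey
\[
|w(t)|_m\le C\int_{-\infty}^te^{C(t-\tau)}|h(\tau)|_m\,d\tau
\]
with the respective sources, where $C$ depends on $m$ and $\bar w$. So they converge as $i\to\infty$ to a flat solution. In the incompressible case time derivatives are recovered from the equation. The same inequality gives uniqueness.
\end{proof}

\begin{lemma}\label{source}
The source $h(\bar w)=F(U^a+\bar w)-\mathcal P(U^a+\bar w)U^a$ is flat and compatible. For $m\ge12$,
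\[
|h(\bar w)|_m\le C_m|\bar w|_m+|h(0)|_m .
\]
On bounded sets for $|\cdot|_{12}$ we also have $|h(\bar w)-h(\bar w')|_{12}\le C|\bar w-\bar w'|_{12}$.
\end{lemma}

\begin{proof}
Compatibility was noted after \eqref{wall}. In the compressible case $h(0)=-\mathcal N(U^a)$ is flat, and $h$ is a smooth function of $(t,x,\bar w)$ with bounded derivatives. The chain rule gives the estimates, because at most one factor in each term has weight above $m/2$.

In the incompressible case only the pressure needs comment. Let $q^a$ be the pressure from Lemma \ref{app}, and $r=\mathcal N(U^a)_v$. Since $v^a$ and $B^a$ are tangent and divergence-free, $\psi=q^a-q[U^a]$ satisfies
\[
\dv\bigl((\nabla\psi-r)/\rho^a\bigr)=c_{U^a},\qquad n\cdot(\nabla\psi-r)|_{\partial\Omega}=0 .
\]
Thus $c_{U^a}=0$, and $\nabla\psi$ and $h(0)$ are flat.

Next let $\psi=q[U^a+\bar w]-q[U^a]$. It solves a Neumann problem for $\dv(\rho^{-1}\nabla\,\cdot\,)$ whose data are bounded in $H^{m-1}(\Omega)\times H^{m-1/2}(\partial\Omega)$ by $C_m|\bar w|_m$. Elliptic regularity with $\rho\in H^{m-1}$ gives $\|\nabla\psi\|_{H^{m-1}}\le C_m|\bar w|_{m-1}$. Write the equation as $\Delta\psi=\nabla\ln\rho\cdot\nabla\psi+\dots$ and use regularity for the Laplacian:
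\[
\|\nabla\psi\|_{H^m}\le C_m\bigl(|\bar w|_m+(1+|\bar w|_m)\|\nabla\psi\|_{H^{m-1}}\bigr)\le C_m|\bar w|_m .
\]
The same argument gives the difference estimate. Differentiating the Neumann problem in $t$ gives flatness.
\end{proof}

\section{Nonlinear instability}

We correct $U^a$ by an iteration on a half-line in time. A similar passage from approximate to exact solutions is used for dispersive equations in \cite{DM}.

\begin{proof}[Proof of Theorem \ref{T2}]
We may assume $\lambda>\Lambda/2$. Let $w^0=0$, and define flat tangent functions $w^i$ on $(-\infty,T]$ by
\[
\mathcal P(U^a+w^i)w^{i+1}=h(w^i).
\]
Put $\|w\|_{m,\Gamma}=\sup_{t\le T}e^{\Gamma(T-t)}|w(t)|_m$, which is finite for flat $w$. For $m\ge14$, and as long as $\|w^i\|_{L^\infty}\le\ep_1$, Lemmas \ref{energy} and \ref{source} give
\begin{equation}\label{it}
\|w^{i+1}\|_{m,\Gamma}\le\frac C\Gamma\bigl(\|w^{i+1}\|_{m,\Gamma}+\|w^i\|_{m,\Gamma}+\|h(0)\|_{m,\Gamma}\bigr).
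\end{equation}
The constant is independent of $i$, $\Gamma$ and $T$ in either of two situations:
\begin{enumerate}
\item[(a)] $\sup_t|w^i|_m\le1$;
\item[(b)] $\sup_t(|w^i|_{m-1}+|w^{i+1}|_{m-1})$ has a given bound.
\end{enumerate}

Choose $\ep_2\le1$ so that $|w|_{14}\le\ep_2$ implies $\|w\|_{L^\infty}\le\ep_1$. Use (a) with $m=14$. Fix $\Gamma\ge4C$, and then take $T$ so negative that $\|h(0)\|_{14,\Gamma}\le\ep_2$. By induction all $w^i$ are defined, and $\|w^i\|_{14,\Gamma}\le\ep_2$.

The differences satisfy
\begin{multline*}
\mathcal P(U^a+w^i)(w^{i+1}-w^i)\\=h(w^i)-h(w^{i-1})-\bigl[\mathcal P(U^a+w^i)-\mathcal P(U^a+w^{i-1})\bigr]w^i .
\end{multline*}
We have $|\nabla_{t,x}w^i|_{12}\le C$, using the equation for $\partial_tw^i$ in the incompressible case. So the right side is bounded in $|\cdot|_{12}$ by $C|w^i-w^{i-1}|_{12}$, with $C$ independent of $\Gamma$ and $T$. If $\Gamma$ was chosen large enough, \eqref{en} gives
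\[
\|w^{i+1}-w^i\|_{12,\Gamma}\le\tfrac12\|w^i-w^{i-1}\|_{12,\Gamma}.
\]
Thus $w^i$ converges to some $w$, and $U=U^a+w$ is tangent and solves $\mathcal P(U)U=F(U)$.

Keep $T$ fixed. Suppose that $m\ge15$ and $\sup_{i,t}|w^i|_{m-1}<\infty$. Then (b) applies, and \eqref{it} gives $\|w^i\|_{m,\Gamma'}\le\|h(0)\|_{m,\Gamma'}$ for all $i$ and all large $\Gamma'$. By induction on $m$, every $|w(t)|_m$ is finite and decays faster than any exponential as $t\to-\infty$. In particular $U$ is smooth.

It remains to recover the constraints. In the compressible case $\mathcal N(U)=0$ implies the continuity equation and
\[
B_t=\nabla\times(v\times B)-v\dv B .
\]
Hence $\int_\Omega|\dv B|$ is conserved. It tends to $0$ as $t\to-\infty$, so $\dv B=0$.

In the incompressible case put $a=\dv v$ and $b=\dv B$. Taking divergences and using \eqref{neu}, we get
\[
\dot a-\rho^{-1}B\cdot\nabla b=c_U,\qquad\dot b-B\cdot\nabla a=0 .
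\]
Since $\int a=0$, integrating the first equation gives $|c_U|\le C(\|a\|+\|b\|)$. So $I=\int\rho a^2+b^2$ satisfies $I'\le CI$. As $v^a$ and $B^a$ are divergence-free, $I$ decays faster than any exponential. Therefore $I=0$. We take $q=q[U]$ and normalize $q^a-q_0$ to have mean zero. Then $q-q^a$ also decays faster than any exponential, by the proof of Lemma \ref{source}.

Thus $U$ solves \eqref{mhd}. By Lemma \ref{app} it satisfies both inequalities in \eqref{anc} near $t=-\infty$, and a translation in time gives them on $t\le0$. Finally, take $U^\delta(t)=U(t-T^\delta)$ and $\ep_0=c/\|\rho_0f\|_{L^\infty}$.
\end{proof}

The last proof adapts the bootstrap argument of \cite{FSV,SS}. It uses only Section 2.

\begin{proof}[Proof of Theorem \ref{T3}]
We may assume $15\lambda>14\Lambda$. Choose a real $f\in\mathcal C\cap C_c^\infty(\Omega)$ with $f_+=\mathbf 1_{(\lambda^2,\infty)}(L)f\ne0$. Suppose that a solution stays in the stated ball. The constants below are uniform for small $\ep_0$.

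Put $w=U-U_0$, omitting $w_q$ from all norms in the incompressible case. The equations give $\|w_t\|\le C\|w\|_{H^1}$; in the incompressible case one pairs the momentum equation with $v_t$ to remove the pressure. The source $h=\mathcal Lw=\mathcal Lw-\mathcal N(U)$ is quadratic, and $w$ is bounded in $C^2$. Interpolation gives
\[
\|h\|\le C\|w\|_{L^\infty}\|w\|_{H^1}\le C\|w\|^{4/7}\|w\|^{1/2}=C\|w\|^{15/14}.
\]

Let $\xi=\int_0^tv\,d\tau$, and let $w'$ solve \eqref{wp} with zero data. The $q,B,S$ components of $\mathcal L(w-w')$ vanish. Integrating them in time shows that $w-w'=w[\xi,\varpi]$ and that \eqref{link} holds, with $\varpi=w_q-w'_q$. By Lemma \ref{lin},
\[
\xi_{tt}=L\xi+\rho_0^{-1}(h_v+\mathcal Kw')\quad\text{in }\mathcal V',\qquad\xi(0)=0,\quad\xi_t(0)=\delta f .
\]
Put $s_t(\zeta)=\sinh(t\sqrt\zeta)/\sqrt\zeta$ and $c_t(\zeta)=(\cosh(t\sqrt\zeta)-1)/\zeta$. Duhamel's formula and an integration by parts in time give
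\[
\xi(t)=\delta s_t(L)f+\int_0^t\bigl[s_{t-\tau}(L)\rho_0^{-1}h_v+c_{t-\tau}(L)\rho_0^{-1}\mathcal K\partial_\tau w'\bigr]d\tau .
\]
For $\zeta\le\Lambda^2$ and $t\ge0$,
\[
|\partial_ts_t|+(1+|\zeta|)^{1/2}|s_t|+(1+|\zeta|)|c_t|\le Ce^{\Lambda t}.
\]
The space $\mathcal V$ is the domain of $(1+|L|)^{1/2}$, and $\rho_0^{-1}\mathcal K$ maps $L^2$ to $\mathcal V'$ by \eqref{weak}. So the integral in $\mathcal V$, its time derivative in $\mathcal H$, and $w'$ in $L^2$ are all bounded by a constant times
\[
I(t)=\int_0^te^{\Lambda(t-\tau)}\|w(\tau)\|^{15/14}d\tau .
\]

Let $y(t)=\delta\|e^{t\sqrt L}f_+\|_{\mathcal H}$. By the spectral theorem, $y(\tau)\le e^{-\lambda(t-\tau)}y(t)$ for $\tau\le t$. The part $f-f_+$ contributes at most $C\delta e^{\lambda t}\le Cy(t)$ to the linear solution. Hence
\[
\|w(t)\|\le C_1y(t)+CI(t),\qquad\|v(t)\|\ge cy(t)-CI(t).
\]
As long as $\|w\|\le2C_1y$ we have $I\le Cy^{15/14}$, because $15\lambda>14\Lambda$. By continuity this bound persists until $y$ reaches a small constant $y_*\le\|f_+\|_{\mathcal H}$, independent of $\delta$ and $\ep_0$. That happens by the time $\lambda^{-1}|\ln\delta|$, since $y(t)\ge\delta e^{\lambda t}\|f_+\|_{\mathcal H}$. At that moment $\|v\|\ge cy_*/2$, which is impossible if $\ep_0$ is small enough.
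\end{proof}

\end{document}
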